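# A uniform Knudsen–Mumford–Waterman theorem, and its failure for regular triangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $d$ there is an integer $c_d$ such that $c_dP$ has a unimodular triangulation for every $d$-dimensional lattice polytope $P$. This was previously known only for $d\le 3$. The triangulation can be chosen flag. In general it cannot be chosen regular: we exhibit tetrahedra of normalized volume $q$ for which a regular unimodular triangulation requires a dilation factor of order at least $\log\log q$.

## 1. Introduction

A triangulation of a lattice polytope $P\subset\mathbb R^d$ is *unimodular* if the vertices of each maximal simplex form an affine basis of $\mathbb Z^d$. It is *flag* if pairwise adjacent vertices always span a simplex. It is *regular* if its maximal simplices are the domains of linearity of a convex function.

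Knudsen, Mumford and Waterman [KKMS] proved in 1973 that some dilation $cP$ has a regular unimodular triangulation. This is the combinatorial core of semistable reduction. It has been an open problem whether a factor $c$ depending only on $d$ suffices for a unimodular triangulation; see [SZ, §1] and [L, §1]. The best previous results are the following.

- For $d\le2$ one can take $c=1$. For $d=3$, Kantor and Sarkaria [KS] showed that $c=4$ works, and Santos and Ziegler [SZ] showed that every $c\ge6$ works. These triangulations were not shown to be regular. (See the end of [SZ, §3]. The word "regular" in the first sentence of §4 of the arXiv version evidently stands for "unimodular".)
- For general $d$, Haase, Paffenholz, Piechnik and Santos [HPPS] bounded $c$ by a doubly exponential function of the volume of $P$. Liu [L] showed that every $c$ above a threshold depending on $P$ works.
- Bruns and Gubeladze [BG] obtained a bound depending only on $d$ for unimodular *covers*, in which simplices may overlap.
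- For triangulations of a simplicial cone of multiplicity $\mu$ by short vectors, von Thaden [vT], improving [BvT], obtained the factor $\mu^{O(d)}$.

We settle the problem both with and without regularity.

**Theorem A.** *For every $d$ there is a positive integer $c_d$ with the following property. If $P$ is a $d$-dimensional lattice polytope and $c$ is a positive multiple of $c_d$, then $cP$ has a flag unimodular triangulation. It can be chosen to refine $cT$, for any given lattice triangulation $T$ of $P$.*

**Theorem B.** *Let $p,q$ be positive integers with $p^2-2q^2=1$, and let*
$$\Delta(p,q)=\operatorname{conv}\{(0,0,0),(1,0,0),(0,0,1),(p,q,1)\}.$$
*If $c\,\Delta(p,q)$ has a regular unimodular triangulation, then $q<(3c)^{9\cdot4^c}$.*

Pell's equation has infinitely many solutions, and regular unimodular triangulations restrict to faces. So the regular analogue of Theorem A fails in every dimension $d\ge3$.

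**Corollary C.**

1. *Every cone spanned by linearly independent $v_1,\dots,v_d\in\mathbb Z^d$ has a triangulation into unimodular cones whose generators lie in $c_d\operatorname{conv}(0,v_1,\dots,v_d)$.*
2. *There are lattice 3-polytopes with a flag unimodular triangulation but no regular unimodular triangulation.*

For (1), triangulate $c_d\operatorname{conv}(0,v_1,\dots,v_d)$ and take the cones over the simplices containing $0$. For (2), take $c_3\Delta(p,q)$ with $q$ large. Part (2) answers Problem 4.7 of Morales [M], who found five-dimensional polytopes with flag unimodular triangulations none of which is regular, and asked for an example of dimension at most four.

We do not estimate $c_d$, and we do not decide whether all sufficiently large $c$ work uniformly in $P$.

**Method.** We start from an idea of Hering and Howard [HH]. To find quadratic Gröbner bases for all even weights at once, they first order monomials by a sum of squares. The lattice points occurring in a minimal monomial then differ by a bounded amount in each coordinate, and only a bounded problem remains.

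We likewise minimize a square to force bounded width, and then solve a finite problem. The rounding argument of [HH] is not available for a general polytope. We replace it by the flatness theorem, which yields one direction of bounded width at a time. A pinwheel dissection makes this work up to the boundary. It is inspired by the alternating placement of monotone paths in [KS, SZ]. Fibred simplices like those in Section 3 also play a central role in [ALT, L].

## 2. Tools

Write $\operatorname{lin}X$ for the linear space parallel to the affine hull of $X$. The *width* of a linear functional $u$ on $X$ is $\max_{x,x'\in X}u(x-x')$. For an affine lattice $L$, put $L^{(\nu)}=x+\frac1\nu(L-x)$, which does not depend on $x\in L$.

We use standard facts on regular subdivisions, and the fact that a polytopal complex can be triangulated without new vertices [DRS]. We also use three classical results.

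**(F) Khinchine's flatness theorem** (see [KL]). For each $e\ge1$ there is a constant $\mathrm{Flt}(e)\geq 1$ with the following property. Let $L$ be a full lattice in an $e$-dimensional space, and let $K$ be a nonempty compact convex set with no point of $L$ in its interior. Then some nonzero functional, integral on $L$, has width at most $\mathrm{Flt}(e)$ on $K$. (If $\dim K<e$, apply Minkowski's theorem to the polar of $K-K$.)

**(KMW) The theorem for complexes** [KKMS, Ch. III]. Let $X$ be a finite abstract simplicial complex. Suppose the affine hull of each simplex $\sigma$ carries an affine lattice $L_\sigma$ containing its vertices, with $L_\tau=L_\sigma\cap\operatorname{aff}\tau$ for each face $\tau$. Then for some $\nu\geq 1$, $X$ has a subdivision that restricts on each $\sigma$ to a unimodular triangulation for $L_\sigma^{(\nu)}$.

**(E) The standard triangulation of a dilated simplex** ([KKMS, Ch. III]; see also [HPPS]). Consider the simplex $\{y\in\mathbb R^n_{\ge0}:\sum y_i=s\}$, with $s$ a positive integer. Call two of its lattice points *close* if each interval sum $y_a+\dots+y_b$ differs on them by at most 1. The sets of pairwise close points form a unimodular triangulation. It is the regular triangulation given by the heights $\sum_{a\le b}(y_a+\dots+y_b)^2$.

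### Flat sets and gluing

Let $V\ne0$ be a rational subspace of $\mathbb R^n$ and let $\Lambda\supseteq\mathbb Z^n$ be a lattice. A set $X$ is **$w$-flat** for $(V,\Lambda)$ if there is a nonzero functional $u$ on $V$, integral on $V\cap\Lambda$, such that
$$|u(x-x')|\le w\quad\text{whenever }x,x'\in X\text{ and }x-x'\in V.$$
Subsets of $w$-flat sets are $w$-flat.

If $\Sigma$ is a simplex with $V\subseteq\operatorname{lin}\Sigma$, its **$V$-core** is the smallest face $F$ with $V\subseteq\operatorname{lin}F$. It is spanned by the vertices whose barycentric coordinates are not constant along $V$. Every simplex having $F$ as a face has the same $V$-core.

**Lemma 1.** *Let $F,G$ be complementary faces of a simplex, with $V\subseteq\operatorname{lin}F$. If a polytope $X\subseteq F$ is $w$-flat, so is the join $X*G$.*

*Proof.* Two points of $X*G$ whose difference lies in $V$ have the same barycentric coordinates at the vertices of $G$. Their difference is therefore $t(x-x')$ with $0\le t\le1$ and $x,x'\in X$. ∎

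**Lemma 2.** *Let $T_1,\dots,T_r$ be finite simplicial complexes in $\mathbb R^n$, with subcomplexes $Y_i\subseteq T_i$ such that $|T_i|\cap|T_j|\subseteq|Y_i|$ for $i\ne j$. Let $\mathcal A$ be a simplicial complex such that every simplex of every $Y_i$ is a union of simplices of $\mathcal A$. Then $\bigcup|T_i|$ has a triangulation in which each simplex lies in a simplex of some $T_i$, and each vertex is a vertex of $\mathcal A$ or the barycentre of a simplex in some $T_i\setminus Y_i$.*

*Proof.* Subdivide $Y_i$ by $\mathcal A$. Then, in order of increasing dimension, replace each simplex of $T_i\setminus Y_i$ by the cone from its barycentre over its subdivided boundary. If the relative interiors of two new simplices from different $T_i$ meet, then both simplices belong to $\mathcal A$, so they coincide. ∎

A *region* is a finite union of full-dimensional rational polytopes in a rational affine subspace of $\mathbb R^n$ whose direction contains $V$. Its interior and boundary are taken in that subspace. A region $Q$ is **good** (for $V$) if there are $N$ and $w$ such that, for *every* lattice $\Lambda\supseteq\mathbb Z^n$, it has a triangulation in which:

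- all vertices lie in $\frac1N\Lambda$;
- the vertices on $\partial Q$ lie in $\frac1N\mathbb Z^n$;
- every simplex is $w$-flat for $(V,\Lambda)$.

**Lemma 3.** *A finite union $Q$ of good regions $Q_i$, in the same affine subspace and with disjoint interiors, is good.*

*Proof.* Choose common constants $N,w$. Only finitely many simplices have all their vertices in $Q\cap\frac1N\mathbb Z^n$. Fix a rational triangulation $\mathcal A$ of $\operatorname{conv}Q$ in which each of them is a union of simplices. It does not depend on $\Lambda$.

Given $\Lambda$, apply Lemma 2 to the triangulations of the $Q_i$, with $Y_i$ their boundary subcomplexes. The barycentres used are interior to $Q$ and lie in $\frac1{(n+1)!N}\Lambda$. All other vertices belong to $\mathcal A$. ∎

The regions in Lemma 3 need not meet face to face.

## 3. The local construction

**Proposition 4.** *Let $F$ be a rational polytope and $0\ne V\subseteq\operatorname{lin}F$ a rational subspace. Suppose no facet $F'$ of $F$ has $V\subseteq\operatorname{lin}F'$. Then $F$ is good.*

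*Proof.* **Step 1: reduction to a join.** Let $\pi$ be the projection along $V$. Choose a rational triangulation of $\pi(F)$ in which the image of each face of $F$ is a subcomplex. Intersecting the faces of $F$ with the preimages of its simplices gives a subdivision of $F$ whose vertices map to vertices. Triangulate this without new vertices. We obtain a rational triangulation $\mathcal K$ of $F$ on which $\pi$ is simplicial.

Group the vertices of a maximal simplex of $\mathcal K$ by their images under $\pi$. Let $\sigma_1,\dots,\sigma_m$ be the faces spanned by the groups with at least two elements. The distinct images are affinely independent, so
$$V=\operatorname{lin}\sigma_1\oplus\dots\oplus\operatorname{lin}\sigma_m,$$
and the $V$-core of the simplex is $J=\sigma_1*\dots*\sigma_m$.

Each maximal simplex contains exactly one such core. Hence the closed stars of the cores cover $F$ and have disjoint interiors. By hypothesis no core lies in $\partial F$, so the relative interior of a core is interior to its star.

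If $J$ is good, then so is its star: join the triangulation of $J$ with the link of $J$ and use Lemma 1. By Lemma 3, it remains to prove that $J$ is good.

**Step 2: the pinwheel.** Split each $\sigma_i$ into two nonempty complementary faces $E_i^+$ and $E_i^-$. For $x\in J$, let $a_i^\pm(x)$ be the sum of its barycentric coordinates at the vertices of $E_i^\pm$. Put
$$\lambda_i=a_i^++a_i^-,\qquad \mu=\min_i\lambda_i.$$
Two points of $J$ differ by a vector of $V$ exactly when they have the same $\lambda=(\lambda_1,\dots,\lambda_m)$.

For $\varepsilon\in\{+,-\}^m$ put $\varepsilon_0=-\varepsilon_m$. Call $i\in\{1,\dots,m\}$ a *switch* if $\varepsilon_i\ne\varepsilon_{i-1}$. There is always at least one switch. Define $B_\varepsilon\subseteq J$ by the conditions
$$a_i^{\varepsilon_{i-1}}\le\mu/2\ \text{ if $i$ is a switch},\qquad a_i^{\varepsilon_{i-1}}\ge\mu/2\ \text{ otherwise}.\tag{1}$$

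We claim that these closed sets cover $J$ and have disjoint interiors. It suffices to show that a point with all $a_i^\pm\ne\mu/2$ lies in exactly one of them. For such a point define $g_i:\{+,-\}\to\{+,-\}$ by $g_i(s)=s$ if $a_i^s>\mu/2$, and $g_i(s)=-s$ otherwise. Then (1) says that $\varepsilon_i=g_i(\varepsilon_{i-1})$ for all $i$.

If $\lambda_i=\mu$, exactly one of $a_i^\pm$ exceeds $\mu/2$, so $g_i$ is constant. Thus $g_m\circ\dots\circ g_1$ is constant. Its value must be $\varepsilon_m$. This determines $\varepsilon_0$ and gives exactly one solution, proving the claim.

Fix $\varepsilon$ and write $B=B_\varepsilon$. Let $A_i=E_i^{\varepsilon_i}$ if $i$ is a switch, and $A_i=\sigma_i$ otherwise. Define the Minkowski sum
$$S=\frac1{2m}\sum_{i=1}^m\bigl(\sigma_i+E_i^{\varepsilon_i}\bigr).\tag{2}$$
Then $\operatorname{lin}S=V$, and each $\frac1{2m}A_i$ is a Minkowski summand of $S$.

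The points of $J$ with a given $\lambda$ form the direct sum $\sum\lambda_i\sigma_i$. Condition (1) reads $a_i^{\varepsilon_i}\ge\lambda_i-\mu/2$ at a switch and $a_i^{\varepsilon_i}\ge\mu/2$ elsewhere. In both cases it cuts $\lambda_i\sigma_i$ down to $\frac\mu2(\sigma_i+E_i^{\varepsilon_i})+(\lambda_i-\mu)A_i$. So the fibre of $B$ over $\lambda$ is
$$m\mu\,S+\sum_i(\lambda_i-\mu)A_i.\tag{3}$$

It follows that $B$ is the union of the full-dimensional polytopes
$$C_j=B\cap\{\lambda_j=\mu\}=\operatorname{conv}\Bigl(S\cup\bigcup_{i\ne j}A_i\Bigr),\qquad 1\le j\le m.$$
Two of them, $C_j$ and $C_k$, meet in the common face where $\lambda_j=\lambda_k$. On the relative interior of $S$, all barycentric coordinates are positive and all inequalities (1) are strict. Hence $\operatorname{relint}S$ lies in the interior of $B$.

By Lemma 3, it remains to prove that $B$ is good.

**Step 3: minimizing a square.** Choose a switch $i_0$ and put
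$$\phi=2m\,a_{i_0}^{-\varepsilon_{i_0}},\qquad f=\phi^2.$$
The affine function $\phi$ vanishes on every $A_i$ and is not constant on $S$.

Choose $N$ so that the vertices of $S$ and of all $A_i$ lie in $\frac1N\mathbb Z^n$. Given $\Lambda$, let $X$ consist of these vertices and all points of $\frac1N\Lambda$ in $\operatorname{relint}S$. Subdivide each $C_j$ regularly, using the points $X\cap C_j$ and the heights $f$. These subdivisions agree on common faces. Triangulate the resulting complex without new vertices.

All vertices lie in $\frac1N\Lambda$, and those on $\partial B$ lie in $\frac1N\mathbb Z^n$. We finish by showing that each maximal cell $D$ of the regular subdivision of $C_j$ is $2m\,\mathrm{Flt}(e)$-flat, where $e=\dim V$.

There is an affine function $\ell$ with $\ell\le f$ on $X\cap C_j$ such that $D$ is the convex hull of the points of $X\cap C_j$ where equality holds. In particular $\ell\le0$ on $A_i$ for $i\ne j$. Put
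$$K=\{y\in S:f(y)\le\ell(y)\},\qquad A_i'=A_i\cap\{\ell=0\}\quad(i\ne j).$$
Then $D\subseteq\operatorname{conv}(K\cup\bigcup_{i\ne j}A_i')$. The set $K$ is compact and convex. It is nonempty because $D$ does not lie in $\{\lambda_j=0\}$.

On $\operatorname{aff}S$, the function $f-\ell$ is a nonconstant convex polynomial, so it has no local maximum. Hence $f<\ell$ on the interior of $K$ in $\operatorname{aff}S$. That interior lies in $\operatorname{relint}S$, so it contains no point of $\frac1N\Lambda$. Apply (F), taking a vertex of $S$ as the origin. We get a nonzero functional $u$ on $V$, integral on $V\cap\Lambda$, of width at most $\mathrm{Flt}(e)$ on $K$.

The same $u$ controls each $A_i'$. Write $S=\frac1{2m}A_i+R$, and choose $y=\frac1{2m}a+r\in K$ with $a\in A_i$ and $r\in R$. For any $a'\in A_i'$, the point $y'=\frac1{2m}a'+r$ lies in $S$ and satisfies $\phi(y')=\phi(y)$ and $\ell(y')\ge\ell(y)$. So $y'\in K$. Thus $K$ contains a translate of $\frac1{2m}A_i'$, and $u$ has width at most $2m\,\mathrm{Flt}(e)$ on $A_i'$.

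Finally, let $x,x'\in D$ with $x-x'\in V$. Write each as a convex combination of one point of $K$ and one point from each nonempty $A_i'$. The coefficients are $m\mu$ and $\lambda_i-\mu$, as in (3), so they are the same for $x$ and $x'$. Therefore $|u(x-x')|\le2m\,\mathrm{Flt}(e)$. ∎

## 4. Uniform unimodular triangulations

A lattice triangulation of a $d$-polytope in $\mathbb R^d$ has **type $(k,w)$** if each $d$-simplex has $k$ linearly independent integer functionals of width at most $w$ on it. The functionals may depend on the simplex.

**Proposition 5.** *Given $0\le k<d$ and $w$, there are $N'$ and $w'$ such that, for every triangulation $T$ of type $(k,w)$, the dilation $N'T$ has a lattice refinement of type $(k+1,w')$.*

*Proof.* In this proof, "bounded" means bounded in terms of $d,k,w$. For each $d$-simplex $\Sigma$, fix $k$ functionals as in the definition and let $V_\Sigma$ be their common kernel. Call $\Sigma$ *finished* if it is $w$-flat for $(V_\Sigma,\mathbb Z^d)$. Call the $V_\Sigma$-core of an unfinished $\Sigma$ an *active face*.

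**Active faces do not conflict.** Let $F$ be the core of an unfinished $\Sigma$, and let $\Sigma'\supseteq F$ be another $d$-simplex. The functionals chosen for $\Sigma'$ have width at most $w$ on $F$. If one were nonzero on $V_\Sigma$, then $F$ would be $w$-flat for $(V_\Sigma,\mathbb Z^d)$, and so would $\Sigma$ by Lemma 1. Hence $V_\Sigma\subseteq V_{\Sigma'}$, and equality holds by dimension.

Consequently $\Sigma'$ also has core $F$, and it is unfinished because $F$ is not $w$-flat. So the $d$-simplices of $T$ are partitioned into the finished simplices and the stars of the active faces.

**Triangulating the stars.** Identify an active face $F$ affinely with $\operatorname{conv}(0,e_1,\dots,e_n)$, where $n\le d$. Then $\mathbb Z^d\cap\operatorname{aff}F$ becomes a lattice $\Lambda\supseteq\mathbb Z^n$. The space $V_\Sigma$ becomes a subspace $V$ defined by equations with integer coefficients of absolute value at most $w$.

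Only finitely many pairs $(n,V)$ can occur. Each satisfies the hypothesis of Proposition 4, because $F$ is a core. So there are $N$ and $w_1\ge w$, depending only on $d,k,w$, such that every active face has a triangulation into $w_1$-flat simplices with vertices in $\frac1N\mathbb Z^d$. Moreover, the vertices on $\partial F$ have barycentric coordinates in $\frac1N\mathbb Z$.

Join this triangulation with the link of $F$ in $T$. This gives a triangulation $T_F$ of the star of $F$, whose simplices are $w_1$-flat by Lemma 1.

**Gluing.** Let $Y_F\subseteq T_F$ be the subcomplex supported on $\partial F*\operatorname{link}F$. For a finished $\Sigma$, let $T_\Sigma=Y_\Sigma$ consist of all faces of $\Sigma$. The star of $F$ meets any other piece only in faces of $T$ that do not contain $F$. So the intersection hypothesis of Lemma 2 holds.

Every simplex of a $Y_F$ or $Y_\Sigma$ lies in a simplex of $T$, and its vertices have barycentric coordinates in $\frac1N\mathbb Z$. It is therefore defined by homogeneous linear equations and inequalities in the barycentric coordinates $x_i$, with integer coefficients bounded by some $b=b(d,N)$.

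Cut every simplex of $T$ by all hyperplanes $\sum b_ix_i=0$ with $b_i\in\mathbb Z$ and $|b_i|\le b$. These subdivisions agree on common faces. Triangulate them without new vertices to obtain $\mathcal A$. Its vertices have bounded denominators.

Lemma 2 now gives a refinement of $T$ with vertices in $\frac1{N'}\mathbb Z^d$, where $N'$ depends only on $d,k,w$. Each of its $d$-simplices $\alpha$ lies in some $\Sigma$ and is $w_1$-flat for $(V_\Sigma,\mathbb Z^d)$.

**The new functional.** Let $u$ witness the flatness of $\alpha$, and let $u_1,\dots,u_k$ be the functionals chosen for $\Sigma$. Apply the Hahn–Banach theorem to the norm with unit ball $\alpha-\alpha$. It extends $u$ to a real functional $\tilde u$ on $\mathbb R^d$ of width at most $w_1$ on $\alpha$.

Since $V_\Sigma\cap\mathbb Z^d$ is a direct summand of $\mathbb Z^d$, the functional $u$ also has an integer extension $u^*$. Write $u^*-\tilde u=\sum t_iu_i$. Then $u^*-\sum\lfloor t_i\rfloor u_i$ is an integer functional, independent of $u_1,\dots,u_k$, of width at most $w_1+kw$ on $\alpha$. Dilate by $N'$ and take $w'=N'(w_1+kw)$. ∎

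**Proposition 6.** *For every $d$ there is $c_d'$ such that $c_d'T$ has a unimodular refinement for every lattice triangulation $T$ of a $d$-polytope.*

*Proof.* Every $T$ has type $(0,1)$. Applying Proposition 5 a total of $d$ times gives a triangulation of type $(d,w)$, with $w$ and the dilation factor depending only on $d$. Its simplices have Euclidean volume at most $w^d$, because a nonsingular integer matrix maps each into a cube of side $w$.

Take the barycentric subdivision and dilate by $(d+1)!$. We obtain a lattice triangulation $T'$ with normalized volumes at most some $M=M(d)$. Its vertices are coloured $0,\dots,d$, with distinct colours in each simplex.

Let $\tau\in T'$ have colour set $I$. Barycentric coordinates identify $\mathbb Z^d\cap\operatorname{aff}\tau$ with an affine lattice $L$ in $\{x\in\mathbb R^I:\sum x_i=1\}$ that contains the unit vectors and lies in $\frac1{M!}\mathbb Z^I$. Consider the finite set of *all* pairs $(I,L)$ with these properties. Order it by
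$$(I',L')\le(I,L)\iff I'\subseteq I\text{ and }L'=L\cap\mathbb R^{I'}.$$

Let $X$ be the simplicial complex of chains of this poset. A chain with top element $(I,L)$ corresponds to a simplex in the barycentric subdivision of the standard simplex of $\mathbb R^I$. Give it the lattice induced by $L^{((d+1)!)}$. These lattices are compatible with faces, so (KMW) gives a subdivision of $X$ and a factor $\nu$. Both depend only on $d$.

The map $\tau\mapsto(I,L)$ induces a simplicial map from the barycentric subdivision of $T'$, with lattice $\frac1{(d+1)!}\mathbb Z^d$, to $X$. It is a lattice isomorphism on each simplex. Pulling back the subdivision of $X$ gives a unimodular refinement of $\nu(d+1)!\,T'$. ∎

## 5. Making the triangulation flag

Theorem A follows from Proposition 6 and the next result, with $c_d=(d+2)c_d'$.

**Proposition 7.** *If $T$ is a unimodular triangulation of a $d$-polytope $P$ and $c\ge d+2$ is an integer, then $cT$ has a flag unimodular refinement.*

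*Proof.* Number the vertices of $T$ from $1$ to $n$. Identify the points of $cP$ with the vectors $x\in\mathbb R^n_{\ge0}$ whose coordinate sum $|x|$ is $c$ and whose support is a face of $T$. Lattice points correspond to integer vectors.

Write each lattice point as $\mathbf 1_S+y$, where $S$ is its support. Then $y\ge0$ and $|y|=c-|S|\ge1$. Call $\mathbf 1_S+y$ and $\mathbf 1_{S'}+y'$ *compatible* if, after possibly exchanging them, one of the following holds:

- $S=S'$, and $y,y'$ are close in the sense of (E);
- $S\subsetneq S'$, $\operatorname{supp}y'\subseteq S$, and $\max\operatorname{supp}y\le\min\operatorname{supp}y'$.

We claim that each $x\in cP$ is uniquely a convex combination, with positive coefficients, of distinct pairwise compatible lattice points.

In such a combination the supports form a chain $S_0\subsetneq\dots\subsetneq S_k$, and every $y$ is supported in $S_0$. Let $\lambda_j$ be the total coefficient of the points with support $S_j$, and let $Y_j$ be the weighted sum of their vectors $y$. With the minimum taken coordinatewise,
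$$\sum_j\lambda_j\mathbf 1_{S_j}=\min(x,1),\qquad\sum_jY_j=x-\min(x,1),\qquad|Y_j|=\lambda_j(c-|S_j|).$$

The first equation determines the $S_j$ and $\lambda_j$. Since $\max\operatorname{supp}Y_j\le\min\operatorname{supp}Y_{j+1}$, the $Y_j$ arise by cutting $x-\min(x,1)$, from left to right, into parts of the prescribed sizes. Finally, (E) applied to $Y_j/\lambda_j$ determines the individual points and coefficients. This proves uniqueness.

The same recipe proves existence. Some coordinate of $x$ is at least 1, so the level sets of $\min(x,1)$ give a chain with $\sum\lambda_j=1$. Its smallest member $S_0=\{i:x_i\ge1\}$ contains the support of $x-\min(x,1)$. The remaining steps then produce pairwise compatible points.

By the claim, the pairwise compatible sets form a triangulation refining $cT$. It is flag by definition. If $\nu x$ is integral for a positive integer $\nu$, then so are all $\nu\lambda_j$ and $\nu Y_j$. By (E), all coefficients then lie in $\frac1\nu\mathbb Z$. Thus each lattice point in the cone over a simplex is an integer combination of its vertices, and the triangulation is unimodular. ∎

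## 6. Regular triangulations need unbounded dilation

We dualize the horizontal slices of a regular triangulation to subdivisions of the plane. We then show that a barrier of steep edges passes from each slice to the next.

Use coordinates $(s,\eta)$ and the maximum norm on $\mathbb R^2$. A *net* is the union of the edges of a polyhedral subdivision of the plane into finitely many, and at least two, convex cells. Edges are closed and may be unbounded. *Slope* always means the absolute slope $|d\eta/ds|\in[0,\infty]$.

**Lemma 8.** *Suppose $c\,\Delta(p,q)$ has a regular unimodular triangulation, with $p,q$ as in Theorem B. Put $K=16c^8$. There are nets $\Gamma_0,\dots,\Gamma_c$ such that:*

1. *$\Gamma_0$ contains a line of slope 1;*
2. *every edge of $\Gamma_c$ has slope less than $q^{-2}$;*
3. *if an edge of $\Gamma_t$ meets an edge of $\Gamma_{t+1}$, their slopes differ by a factor of at most $K$.*

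*Proof.* For $(a,b)\in\mathbb R^2$ put $x=a-\sqrt2\,b$ and $y=a+\sqrt2\,b$. Nonzero integer vectors satisfy $|xy|\ge1$.

Let $\omega$ be a convex function inducing the triangulation. For $\xi=(s,\eta)$ and real $t\in[0,c]$, define
$$G_t(\xi)=\max\{sx+\eta y-\omega(a,b,t):(a,b,t)\in c\,\Delta(p,q)\},$$
and let $M_t(\xi)$ be the set of maximizers. For integer $t$, let $\Gamma_t$ be the net formed by the domains of linearity of the convex piecewise linear function $G_t$.

Each edge of $\Gamma_t$ is dual to a segment. This segment equals $M_t(\xi)$ for $\xi$ in the relative interior of the edge, and is contained in $M_t(\xi)$ at its endpoints. If the segment has direction $(a,b)$, the edge has slope $|x/y|$.

The bottom and top slices are segments with directions $(1,0)$ and $(p,q)$. The corresponding slopes are $1$ and $(p+\sqrt2q)^{-2}$. This proves (1) and (2).

Fix $\xi$. The function $t\mapsto G_t(\xi)$ is concave and piecewise linear. Its breakpoints are integers, because the vertices of the triangulation have integer heights. For an integer $t$, let $\gamma$ be its derivative on $(t,t+1)$. The function $sx+\eta y-\omega(a,b,h)-\gamma h$ attains its maximum on a simplex $\Phi$ of the triangulation. The slices of $\Phi$ at heights $t$ and $t+1$ are $M_t(\xi)$ and $M_{t+1}(\xi)$.

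In particular, the endpoints of a dual segment are vertices of an integer-height slice of a lattice simplex of height at most $c$. Each therefore has denominator at most $c$.

Now suppose edges of $\Gamma_t$ and $\Gamma_{t+1}$ meet at $\xi$. Their dual segments, with difference vectors $v,v'$, both lie in $\Phi$. The convex hull of the two segments has normalized volume $|\det(v,v')|$, so $|\det(v,v')|\le1$. Multiply $v$ and $v'$ by positive integers at most $c^2$ to obtain integer vectors $(a,b)$ and $(a',b')$. Then
$$|xy'-x'y|=2\sqrt2\,|ab'-a'b|\le3c^4,\qquad|xy'|\,|x'y|\ge1.$$
The ratio of slopes $\rho=|xy'|/|x'y|$ therefore satisfies $|\rho^{1/2}-\rho^{-1/2}|\le3c^4$. Hence $K^{-1}\le\rho\le K$. ∎

A **$C$-graph** is the graph $H=\{\eta=h(s)\}$ of a $(1/C)$-Lipschitz function $h:\mathbb R\to\mathbb R$. For $z=(s,\eta)$ put $\delta(z,H)=|\eta-h(s)|$.

A **$(C,k)$-barrier** in a net $\Gamma$ is a chain of nonempty sets $E_k\subseteq\dots\subseteq E_0$ such that:

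- **(B1)** each point of $E_0$ lies on an edge of $\Gamma$ of slope at least $1/C$;
- **(B2)** for $1\le j\le k$, each $z\in E_j$ and each $C$-graph $H$, there is $z'\in E_{j-1}\cap H$ with $\|z-z'\|\le C\,\delta(z,H)$.

A barrier remains a barrier when $C$ increases. Taking every $E_j$ to be one line of slope 1 gives a $(2,k)$-barrier for any $k$.

**Lemma 9.** *Let $C,K\ge1$, and let $\Gamma,\Gamma'$ be nets. Suppose that the slopes of an edge of $\Gamma$ and an edge of $\Gamma'$ differ by a factor of at most $K$ whenever the edges meet. If $\Gamma$ has a $(C,k+1)$-barrier, then $\Gamma'$ has a $(C',k)$-barrier, where $C'=2000(k+1)K^2C^3$.*

*Proof.* Let $(E_j)$ be the given barrier. Put $A=5KC$ and $\theta=1/(2k+2)$, so that $C'=40A^2C/\theta$. Let $r(z)$ be the distance from $z$ to $\Gamma'$.

**Step 1: a steep wall near each $z\in E_1$.** Suppose $r=r(z)>0$, and translate so that $z=0$. The closed cell $R$ of $\Gamma'$ containing $z$ contains $[-r,r]^2$. We claim that it does not contain both points $(\pm Ar,0)$.

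Suppose it does. Some boundary point $(s_0,\eta_0)$ of $R$ has norm $r$. Since $|s_0|<Ar$, this point lies on the upper or lower boundary of $R$. By symmetry, assume the upper. Over $[-Ar,Ar]$ that boundary is the graph of a finite concave function $h\ge0$ with $h(s_0)\le r$.

For $|s|\le Ar/2$, concavity and nonnegativity give $h(s)\le\frac{3A/2}{A-1}\,r\le2r$. They then show that $h$ is $(4/A)$-Lipschitz on this smaller interval. Extend it by constants outside this interval to obtain a $C$-graph $H$.

By (B2), some $z'\in E_0\cap H$ has $\|z'\|\le2Cr<Ar/2$. So $z'$ lies on an edge of $\Gamma'$ of slope at most $4/A<1/(KC)$. By (B1) it also lies on an edge of $\Gamma$ of slope at least $1/C$. This contradiction proves the claim.

By symmetry, suppose $(Ar,0)\notin R$. For $|\eta|\le r$, the right boundary of $R$ is a graph $s=g(\eta)$, with $g$ positive and concave and $g(0)\le Ar$. Hence $g\le2Ar$ on $[-r,r]$, and $g$ is $4A$-Lipschitz on $[-r/2,r/2]$. For $0\le\tau\le1/2$ define the *wall*
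$$W_z(\tau)=z+\{(g(\eta),\eta):|\eta|\le\tau r\}.$$
If $r(z)=0$, put $W_z(\tau)=\{z\}$.

In both cases, every point of the wall is within $2A\,r(z)$ of $z$ and lies on an edge of $\Gamma'$ of slope at least $1/(4A)$. When $r(z)=0$, the slope bound follows from (B1) and the hypothesis.

**Step 2: moving along a wall.** Let $b\in W_z(\tau)$ with $\tau+\theta\le1/2$. Let $H$ be a $C'$-graph with $\delta(b,H)\le\theta r(z)/2$. We claim that
$$H\text{ meets }W_z(\tau+\theta)\text{ within distance }8A\,\delta(b,H)\text{ of }b.\tag{4}$$
This is trivial if $r(z)=0$. Otherwise use the coordinates of Step 1, and let $h$ define $H$. The function $\eta\mapsto\eta-h(g(\eta))$ increases at rate at least $1-4A/C'\ge1/2$ on $[-r/2,r/2]$. So it vanishes within $2\delta(b,H)\le\theta r$ of the height of $b$. Since $g$ is $4A$-Lipschitz, (4) follows.

**Step 3: the new barrier.** For $0\le j\le k$ put
$$E_j'=\bigcup_{z\in E_{j+1}}W_z\bigl((k+1-j)\theta\bigr).$$
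These sets are nonempty and nested, and they satisfy (B1) with constant $C'$. To prove (B2), let $j\ge1$, $z\in E_{j+1}$ and $b\in W_z((k+1-j)\theta)$. Let $H$ be a $C'$-graph and put $\delta=\delta(b,H)$.

If $\delta\le\theta r(z)/2$, then (4) gives the required point of $E'_{j-1}\cap H$, because $z\in E_j$.

Otherwise $\|z-b\|\le2A\,r(z)\le4A\delta/\theta$, and so
$$\delta(z,H)\le\delta+2\|z-b\|\le9A\delta/\theta.$$
By (B2) for $\Gamma$, there is $z'\in E_j\cap H$ with $\|z'-z\|\le9AC\delta/\theta$. Since $b\in\Gamma'$,
$$r(z')\le\|z'-b\|\le13AC\delta/\theta.$$

The single point $b_0$ of $W_{z'}(0)$ has the same height as $z'\in H$ and is within $A\,r(z')$ of it. Thus $\delta(b_0,H)\le A\,r(z')/C'\le\theta r(z')/2$. By (4), $H$ contains a point $b'\in W_{z'}(\theta)\subseteq E'_{j-1}$. Finally,
$$\|b'-b\|\le2A\,r(z')+\|z'-b\|\le39A^2C\delta/\theta\le C'\delta.\qquad∎$$

**Proof of Theorem B.** Take the nets of Lemma 8 and put $C_0=(3c)^{18}$, so that $C_0\ge2000\,cK^2$. The net $\Gamma_0$ has a $(C_0,c)$-barrier. If $C\ge C_0$ and $k+1\le c$, the constant in Lemma 9 satisfies $C'\le C^4$. By induction, $\Gamma_t$ has a $(C_0^{4^t},c-t)$-barrier.

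In particular, $\Gamma_c$ has an edge of slope at least $C_0^{-4^c}$. All its edges have slope less than $q^{-2}$. Hence $q^2<C_0^{4^c}$, which is the stated bound. ∎
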